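# Detecting geometry in random graphs: the sharp threshold and the critical window, from dense graphs to bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bubeck, Ding, Eldan and Rácz that the spherical random geometric graph of constant average degree is indistinguishable from the Erdős–Rényi graph once $d\gg\log^3 n$. More generally, whenever $p$ and $1-p$ are $\Omega(1/n)$, the total variation distance between the two graphs is $O(\sqrt{(nh(p))^3/d})$, where $h$ is the binary entropy. This bound holds for every connection function of the inner product. For the usual threshold model with $p\le1/2$, we also determine the likelihood ratio and the limiting distance throughout the critical window. When $np\to\infty$, the limit is the error-function profile found by Rácz and Richey for Wishart matrices. When $np$ converges, it is the distance between two explicit Poisson laws.

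## 1. Introduction

Let $x_1,\dots,x_n$ be independent with the uniform law $\sigma$ on $\mathbb S^{d-1}$. The random geometric graph $G(n,p,d)$ joins $i$ and $j$ when $\langle x_i,x_j\rangle\ge\tau$, where $\tau$ is chosen to give edge probability $p$. Write $P$ for its law and $Q$ for the law of $G(n,p)$. Put $h(p)=-p\log p-(1-p)\log(1-p)$. In which dimensions can $P$ be distinguished from $Q$?

For fixed $p$, Bubeck, Ding, Eldan and Rácz [BDER] showed that the threshold is $d\asymp n^3$. They used the transition from Wishart to GOE matrices, also studied in [JL]. Rácz and Richey [RR] proved that the distance between these matrix ensembles tends to $\operatorname{Erf}(1/(4\sqrt{3c}))$ when $d/n^3\to c$.

For sparse graphs, the matrix comparison is far from sharp. For $p=\lambda/n$, [BDER] showed that triangles detect the geometry when $d\ll\log^3n$, and conjectured that no test does when $d\gg\log^3n$. Liu, Mohanty, Schramm and Yang [LMSY] showed that signed triangles succeed when $d\ll(nh(p))^3$, and conjectured that this is the threshold in general.

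### Previous results

The following conditions were known to imply $\mathrm{TV}(P,Q)\to0$. Here $\eta>0$ is any constant.

| Source | Density | Dimension |
|---|---|---|
| [BDER] | $p$ fixed | $d\gg n^3$ |
| Brennan–Bresler–Nagaraj [BBN] | $p=\Theta(1/n)$ | $d\gg n^{3/2}\operatorname{polylog}n$ |
| [LMSY] | $p=\Theta(1/n)$ | $d\gg\log^{36}n$ |
| [LMSY] | $1/n\ll p\ll1$ | $d\gg n^3p^2\operatorname{polylog}n$ |
| Hunter–Milojević–Sudakov [HMS] | $n^{-1/5}\operatorname{polylog}n\le p\le1/3$ | $d\gg(nh(p))^3$ |
| Du–Mao–Sun–Wu–Xu [D1] | $\eta/n\le p\le1-\eta$ | $d\gg(nh(p))^3$ and $d\ge(1+\eta)n$ |
| Du–Mao–Sun–Wu–Xu [D2] | $n^{-1+\eta}\le p=o(1)$ | $d\gg(nh(p))^3$ |

Thus the conjecture remained open for average degree $n^{o(1)}$, including its original constant-degree form. Mao and Wee [MW] determined the critical window for fixed $p$.

### New results

Our first theorem allows any measurable $W:[-1,1]\to[0,1]$ with $\mathbb EW(\langle x_1,x_2\rangle)=p$. The function may depend on $n$ and $d$. Given the points, the edge indicators $A_{ij}$ are independent with means $W(\langle x_i,x_j\rangle)$. We again write $P$ for the law of $A$.

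**Theorem 1.** For every $K\ge1$ there are $C$ and $n_0$ such that the following holds for all $n\ge n_0$ and all $W$ with $\min(p,1-p)\ge1/(Kn)$. If $d\ge(nh(p))^2(\log n)/K$, then
$$\mathrm{KL}(P\|Q)\le C\,\frac{(nh(p))^3}{d}.$$
Moreover, $\mathrm{TV}(P,Q)\le C\sqrt{(nh(p))^3/d}$ for every $d\ge2$.

This proves both conjectures. In particular,
$$\mathrm{TV}\big(G(n,\lambda/n,d),\,G(n,\lambda/n)\big)\to0\qquad\text{when } d\gg\log^3n.$$

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Define
$$n_*=\frac{n\,\varphi(\Phi^{-1}(p))^2}{p(1-p)}\asymp nh(p),\qquad \chi_{ij}=\frac{A_{ij}-p}{\sqrt{p(1-p)}},\qquad S=\binom n3^{-1/2}\sum_{i<j<v}\chi_{ij}\chi_{iv}\chi_{jv}.$$
Let $\Delta$ be the number of triangles. We write $o_Q(1)$ for a term tending to zero in $Q$-probability.

**Theorem 2.** Consider $G(n,p,d)$ with $p\le1/2$ and $d/n_*^3\to c\in(0,\infty)$.

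(a) If $np\to\infty$, then
$$\log\frac{dP}{dQ}=\frac{S}{\sqrt{6c}}-\frac1{12c}+o_Q(1),\qquad \mathrm{TV}(P,Q)\to\operatorname{Erf}\Big(\frac1{4\sqrt{3c}}\Big).$$

(b) If $np\to\lambda\in(0,\infty)$, put $\beta=(c\lambda^3)^{-1/2}=\lim(2\log n)^{3/2}/\sqrt d$. Then
$$\log\frac{dP}{dQ}=\beta\Delta-(e^\beta-1)\frac{\lambda^3}6+o_Q(1),\qquad \mathrm{TV}(P,Q)\to\mathrm{TV}\Big(\mathrm{Poi}\big(\tfrac{\lambda^3}6\big),\mathrm{Poi}\big(e^\beta\tfrac{\lambda^3}6\big)\Big).$$

Thus triangle counts, signed in case (a), carry asymptotically all the information in the window. For fixed $p$, part (a) is the theorem of [MW]. The cases with $p\to0$ are new.

Both theorems rest on an information bound. Write $A[T]$ for the graph induced on $T$, and abbreviate $A[\{1,\dots,v\}]$ to $A[v]$.

**Theorem 3.** Under the hypotheses of the KL bound in Theorem 1, every set $T$ of $t\le\log n$ vertices satisfies
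$$I(x_T;A\mid A[T])\le Cte^t\,\frac{nh(p)}{\sqrt d}\,h(p).$$

In the threshold model, $I(x_1,x_2;A_{12})=h(p)$. So the rest of the graph adds only a vanishing fraction of the information in that single bit.

### Method and credit

We expose one vertex at a time, following [BBN, LMSY]. We expand the law of its neighbourhood in the Fourier basis, whose coefficients are posterior expectations, following Mao, Wu and Xu [MWX]. The cavity method was applied to this problem in [LMSY]. In [D2], degree bounds remove the high Fourier levels, and a cavity recursion controls a fixed finite family of spherical harmonics. That argument requires polynomial average degree.

We run the recursion on mutual information instead. Let $J(s)$ be the information about one point contained in the graph and $s$ other points. After those $s$ points are revealed, the posterior is still invariant under all rotations fixing them. The neighbourhood of a new point therefore depends on only $s$ of its $d$ coordinates. We combine this symmetry with moment estimates valid up to order $\log n$ to obtain a contraction for $\max_s e^{-s}J(s)$. The proofs use none of the results in the table.

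## 2. Estimates for stars

In Sections 2–4 we assume the hypotheses of the KL bound. Replacing $W$ by $1-W$, we may assume $p\le1/2$. Constants $C$ depend only on $K$ and may change between occurrences, and $n$ is large in terms of $K$. Put
$$k=np,\quad L=\log\frac1p,\quad h=h(p),\quad \Lambda=\log(nd),\quad \varepsilon=\frac{kL}{\sqrt d},\quad m=\lceil40(k+\Lambda)\rceil.$$

We have $pL\le h\le3pL$. Concavity of $k\mapsto k\log(n/k)$ gives $kL\ge(\log n)/C$. Treating $d\le n^3$ and $d>n^3$ separately, we obtain
$$\varepsilon^2\Lambda\le C,\qquad \Lambda^3\le Cd,\qquad L\le\Lambda,\qquad mL^2\le Cd,\qquad \varepsilon^2h\ge e^{-\Lambda}.\tag{1}$$
In particular, $\varepsilon\to0$ uniformly as $n\to\infty$.

Let $\kappa(z,x)=W(\langle z,x\rangle)/p-1$. For every unit vector $z$,
$$|\kappa|\le e^L,\qquad \int\kappa(z,x)\,\sigma(dx)=0,\qquad \int|\kappa(z,x)|\,\sigma(dx)\le2.$$

We use some standard facts about $x\sim\sigma$. The bound $\mathbb Ee^{\langle v,x\rangle}\le e^{|v|^2/(2d)}$ gives
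$$\mathbb P(\langle z,x\rangle\ge y)\le e^{-dy^2/2}\quad(y\ge0),\qquad \mathbb Ee^{d|\Pi x|^2/4}\le2^{s/2}\tag{2}$$
for unit $z$ and any orthogonal projection $\Pi$ of rank $s$.

If $q<d$ and unit vectors $z_1,\dots,z_q$ have invertible Gram matrix $\Sigma$, then $\xi=(\sqrt d\langle z_j,x\rangle)_{j\le q}$ has density
$$f_\Sigma(\xi)=\frac{\Gamma(d/2)}{\Gamma(\frac{d-q}2)(\pi d)^{q/2}\sqrt{\det\Sigma}}\Big(1-\frac rd\Big)_+^{(d-q-2)/2},\qquad r=\xi^{\mathsf T}\Sigma^{-1}\xi.\tag{3}$$
For fixed $q$ and $r\le d/2$, this equals the $N(0,\Sigma)$ density times $\exp(O_q((1+r^2)/d))$. We write $f_1$ for the case $q=1$.

**Lemma 4.** Let $1\le q\le6\Lambda$, and let unit vectors $z_1,\dots,z_q$ have Gram matrix $\Sigma$. Put $g=\min(1,\|\Sigma-I\|_{\rm op})+\sqrt{q/d}$. Then
$$\Big|\int\prod_{j=1}^q\kappa(z_j,x)\,\sigma(dx)\Big|\le(CLg)^{q/2}e^{CqLg}.$$

*Proof.* If $g\ge1/50$, use $|\kappa|\le e^L$. Assume $g<1/50$. Let $\kappa_0(y)=W(y/\sqrt d)/p-1$ for $|y|\le\sqrt d$, and let it vanish elsewhere. We must bound $\int f_\Sigma(\xi)\prod_j\kappa_0(\xi_j)\,d\xi$.

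*Step 1: a complex Gaussian mixture.* Put $a=(d-q)/2$ and $\omega=1+iu$. Fourier inversion of the Gamma density gives
$$\frac{y_+^{a-1}}{\Gamma(a)}=\frac1{2\pi}\int_{\mathbb R}e^{\omega y}\omega^{-a}\,du.$$
Taking $y=(d-r)/2$ in (3), we get
$$f_\Sigma(\xi)=\frac{1}{(2\pi)^{q/2}\sqrt{\det\Sigma}}\int_{\mathbb R}\psi(u)e^{-\omega r/2}\,du,\qquad \psi(u)=\frac{\Gamma(d/2)}{2\pi}\Big(\frac d2\Big)^{1-d/2}e^{\omega d/2}\omega^{-a}.$$
By Stirling's formula, $|\psi(u)|\le C\sqrt d\,(1+u^2)^{-d/8}$.

The range $|u|>1$ contributes at most $e^{qL-d/C}\le d^{-q}$, because $q(L+\log d)\le12\Lambda^2=o(d)$. This is within the claimed bound. From now on $|u|\le1$, so $|\psi(u)|\le C\sqrt d\,e^{-du^2/16}$.

*Step 2: factorization.* Let $H=I-\Sigma^{-1}$, so $\|H\|_{\rm op}\le2g$. Diagonalizing $H$ gives a complex symmetric $R$ with $R^2=\omega H$ and $\|R\|_{\rm op}^2\le3g$. Let $\zeta$ be a real standard Gaussian vector in $\mathbb R^q$, and put $\eta=R\zeta$. Then
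$$e^{-\omega r/2}=e^{-\omega|\xi|^2/2}\,\mathbb E e^{\sum_j\eta_j\xi_j}.$$
Since $3g<1$, Fubini's theorem applies and gives
$$(2\pi)^{-q/2}\int e^{-\omega r/2}\prod_j\kappa_0(\xi_j)\,d\xi=\mathbb E\prod_jM(\eta_j),$$
where
$$M(v)=\int\kappa_0(y)e^{-iuy^2/2+vy}\varphi(y)\,dy.$$

*Step 3: one factor.* On $|y|\le10\sqrt\Lambda$ we have $\varphi=(1+O(\Lambda^2/d))f_1$. Outside this interval, both densities have mass at most $2e^{-50\Lambda}$. Hence
$$\int|\kappa_0|\varphi\le3,\qquad \Big|\int\kappa_0\varphi\Big|\le\frac{C\Lambda^2}d\le Cd^{-1/3}\le C\sqrt g.$$
Also, $|\kappa_0(y)|\varphi(y)\le e^{-y^2/4}$ for $|y|>2\sqrt L$. Split the integral at $|y|=2\sqrt L$ and use
$$|e^{-iuy^2/2+vy}-1|\le|u|y^2/2+|vy|e^{|vy|}.$$
This gives
$$|M(v)|\le C\big(\sqrt g+L|u|+\sqrt L\,|v|\big)\exp\big(2\sqrt L\,|v|+2|v|^2\big).$$

*Step 4: the product.* Put $\rho=|\zeta|/\sqrt q$. Then $\sum_j|\eta_j|^2\le3gq\rho^2$ and $\sum_j|\eta_j|\le q\rho\sqrt{3g}$. Moreover,
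$$2\rho\sqrt{3Lg}+6g\rho^2\le24Lg+\rho^2/4.$$
The arithmetic–geometric mean inequality now gives
$$\prod_j|M(\eta_j)|\le C^q(\sqrt{Lg}+L|u|)^q\,e^{24qLg}\,(1+\rho)^qe^{q\rho^2/4}.$$
Since $1+\rho\le Ce^{\rho^2/8}$, we have $\mathbb E[(1+\rho)^qe^{q\rho^2/4}]\le C^q$. Also $(\det\Sigma)^{-1/2}\le C^q$. Integrating over $u$ yields the bound
$$C^q\big(\sqrt{Lg}+L\sqrt{q/d}\big)^qe^{24qLg}.$$
Finally, (1) gives $L\sqrt{q/d}\le\min(C,Lg)\le C\sqrt{Lg}$. ∎

Call a subspace $\mathcal H$ and a unit vector $z$ *admissible* if
$$\dim\mathcal H\le\Lambda\qquad\text{and}\qquad|\Pi_{\mathcal H}z|^2\le100\Lambda/d.$$
Let $O$ be a Haar orthogonal map fixing $\mathcal H$ pointwise, and define
$$F_t(x_1,\dots,x_t)=\mathbb E_O\prod_{i=1}^t\kappa(Oz,x_i).\tag{4}$$
This function has mean zero under $\sigma^{\otimes t}$. Its norms below refer to that measure.

**Lemma 5.** Let $(\mathcal H,z)$ be admissible. If $q$ is even, $2\le q\le6\Lambda$ and $qt\le2m$, then
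$$\|F_t\|_q^2\le(CqtL^2/d)^{t/2}.$$

*Proof.* Let $z_1,\dots,z_q$ be independent copies of $Oz$, and put $N=qt$. By Fubini's theorem and Lemma 4,
$$\|F_t\|_q^q=\mathbb E\Big(\int\prod_j\kappa(z_j,x)\,\sigma(dx)\Big)^t\le\mathbb E\big[(CLg)^{N/2}e^{CNLg}\big].$$
Write $z_j=z_0+\sqrt{1-|z_0|^2}\,y_j$, where $z_0=\Pi_{\mathcal H}z$ and the $y_j$ are independent uniform unit vectors in $\mathcal H^\perp$. If $\Sigma_y$ is their Gram matrix, then
$$\|\Sigma-I\|_{\rm op}\le q|z_0|^2+\|\Sigma_y-I\|_{\rm op}.$$
By (1), $q|z_0|^2\le C\sqrt{q/d}$.

The singular value bound for independent spherical columns [V, Theorem 5.58] gives
$$\mathbb P\Big(\min(1,\|\Sigma_y-I\|_{\rm op})>C\frac{\sqrt q+u}{\sqrt d}\Big)\le2e^{-u^2}\qquad(u\ge0).$$
So $g$ satisfies a tail bound of the same form. Consequently $\mathbb Eg^N\le(CN/d)^{N/2}$, and
$$\mathbb Ee^{CNLg}\le C\exp\big(CNL\sqrt{q/d}+CN^2L^2/d\big)\le C^N,$$
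since $NL^2\le Cd$. Cauchy–Schwarz gives $\|F_t\|_q^q\le(CNL^2/d)^{N/4}$. ∎

**Lemma 6.** Let $(\mathcal H,z)$ be admissible, let $1\le t\le\Lambda$, and put $\alpha=\Lambda L^2/d$. Then $F_t=F_t'+F_t''$, where
$$\|F_t'\|_\infty^2\le(C\alpha)^{t/2},\qquad \|F_t''\|_2^2\le(C\alpha)^{t/2}e^{-20\Lambda}.$$
Moreover, every probability measure $\mu$ on $(\mathbb S^{d-1})^t$ satisfies
$$\Big(\int F_t'\,d\mu\Big)^2\le\gamma_t\,\mathrm{KL}(\mu\|\sigma^{\otimes t}),\qquad\text{where}\quad \gamma_1=\frac{CL}{\sqrt d},\quad\gamma_t=\frac{(C\alpha)^{t/2}}\Lambda\ \ (t\ge2).$$

*Proof.* Put $q_0=2\lceil\Lambda/t\rceil+2$. Then $(q_0-2)t\ge2\Lambda$ and $q_0t\le6\Lambda$. By Lemma 5, $\|F_t\|_{q_0}\le B:=(C\alpha)^{t/4}$.

Let $F_t'$ be $F_t\mathbf 1\{|F_t|\le e^{10t}B\}$ minus its mean. The supremum bound follows, and
$$\|F_t''\|_2^2\le\mathbb E\big[F_t^2;\,|F_t|>e^{10t}B\big]\le B^2e^{-10t(q_0-2)}\le B^2e^{-20\Lambda}.$$

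For even $q\le q_0$, Lemma 5 gives
$$\|F_t'\|_q^2/q\le4t\,(qt)^{t/2-1}(CL^2/d)^{t/2}.$$
For $q>q_0$, we have $\|F_t'\|_q^2/q\le4e^{20t}B^2t/\Lambda$. Each bound is at most $\gamma_t$, with a suitable constant. Hence $F_t'$ is subgaussian with variance proxy $C\gamma_t$.

Finally, the variational formula for relative entropy gives the standard implication
$$\log\int e^{uf}\,d\nu\le\frac{\gamma u^2}2\ \text{ for all }u\in\mathbb R\quad\Longrightarrow\quad\Big(\int f\,d\mu\Big)^2\le2\gamma\,\mathrm{KL}(\mu\|\nu).\tag{5}$$
Enlarging the constant in $\gamma_t$ completes the proof. ∎

## 3. Low Fourier levels control a random neighbourhood

Let $|V|\le n$ and $Q_V=\mathrm{Bern}(p)^{\otimes V}$. We identify $B\in\{0,1\}^V$ with a subset of $V$. The functions
$$\chi_T(B)=\prod_{i\in T}\frac{B_i-p}{\sqrt{p(1-p)}}$$
form an orthonormal basis of $L^2(Q_V)$. Write $\ell^{\le m}$ for the projection of $\ell$ onto the levels $|T|\le m$.

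**Lemma 7.** Let $\ell$ be a random probability density with respect to $Q_V$, with $\mathbb E\ell(B)=1$ for each fixed $B$. For an event $\mathcal E$, put $X=\mathbb E[\mathbf 1_{\mathcal E}\|\ell^{\le m}-1\|_2^2]$. Then
$$\mathbb E\big[\mathbf 1_{\mathcal E}\|\ell-\ell^{\le m}\|_1\big]\le(2+X)e^{-20\Lambda},\qquad \mathbb E\big[\mathbf 1_{\mathcal E}\,\mathrm{KL}(\ell Q_V\|Q_V)\big]\le5X+e^{-15\Lambda}.$$

*Proof.* Let $f=\operatorname{sign}(\ell-\ell^{\le m})$. Möbius inversion gives $f(B)=\sum_{T\subseteq B}f_T$ with $|f_T|\le2^{|T|}$. Let $\tilde f$ retain only the terms with $|T|\le m$. It has degree at most $m$, and
$$|f(B)-\tilde f(B)|\le\sum_{j>m}2^j\binom{|B|}j\le2^{-m}5^{|B|}.$$
Since $\ell-\ell^{\le m}$ is orthogonal to $\tilde f$,
$$\|\ell-\ell^{\le m}\|_1=\int(\ell-\ell^{\le m})(f-\tilde f)\,dQ_V\le2^{-m}\Big(\int5^{|B|}\ell\,dQ_V+e^{12k}\|\ell^{\le m}\|_2\Big).$$
Here we used $\int25^{|B|}dQ_V\le e^{24k}$. The integral on the right has expectation at most $e^{4k}$. Also $\|\ell^{\le m}\|_2\le1+\|\ell^{\le m}-1\|_2^2$ and $2^{-m}e^{12k}\le e^{-20\Lambda}$. The first claim follows.

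Put $\Psi(y)=y\log y-y+1$. Since $0\le\ell\le e^{nL}$,
$$\Psi(\ell)\le\min\big((\ell-1)^2,\ nL|\ell-1|\big).$$
At each point, either $|\ell-1|\le2|\ell^{\le m}-1|$ or $|\ell-1|\le2|\ell-\ell^{\le m}|$. Thus
$$\Psi(\ell)\le4(\ell^{\le m}-1)^2+2nL|\ell-\ell^{\le m}|.$$
Integrate and apply the first claim. ∎

## 4. The information recursion

Put $z=x_n$. For $0\le s\le n-1$, let
$$\mathcal G_s=(x_1,\dots,x_s,A[n-1]),\qquad V_s=\{s+1,\dots,n-1\},\qquad B^{(s)}=(A_{in})_{i\in V_s}.$$
The point $z$ is independent of $\mathcal G_s$, and $B^{(s)}$ has law $Q_{V_s}$. Define
$$J(s)=I(z;\,x_1,\dots,x_s,A),\qquad D(s)=\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(B^{(s)}\mid z,\mathcal G_s)\,\big\|\,Q_{V_s}\big).$$

**Proposition 8.** We have
$$J(s)\le2e^sh\ \text{ for all }s,\qquad D(s)\le C\varepsilon e^sh\ \text{ for }s\le\Lambda,\qquad D(0)\le C\varepsilon^2h.$$

*Proof.* *Step 1: chain rules.* We have $J(s)=I(z;(A_{in})_{i<n}\mid\mathcal G_s)$, and each edge has entropy $h$. Also $I(z;B^{(s)}\mid\mathcal G_s)\le D(s)$. Therefore
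$$J(s)\le nh,\qquad J(s)\le sh+D(s).\tag{6}$$

For $T\subseteq V_s$ of size $t$, let $\mu_T$ be the law of $x_T$ given $\mathcal G_s$. Reveal the points of $T$ one at a time. Exchangeability and the monotonicity of $J$ give
$$\mathbb E\,\mathrm{KL}(\mu_T\|\sigma^{\otimes t})=I(x_T;\mathcal G_s)\le tJ(s+t-1).\tag{7}$$

*Step 2: symmetry.* Fix $s\le\Lambda$. The density of $B^{(s)}$ given $(z,\mathcal G_s)$ is
$$\ell=\sum_{T\subseteq V_s}\Big(\frac p{1-p}\Big)^{|T|/2}a_T\chi_T,\qquad a_T=\int\prod_{i\in T}\kappa(z,x_i)\,\mu_T(dx_T).\tag{8}$$
Let $\mathcal H=\operatorname{span}(x_1,\dots,x_s)$. The likelihood of $A[n-1]$ depends only on inner products. Hence $\mu_T$ is invariant under applying any orthogonal map that fixes $\mathcal H$ pointwise to all its coordinates. Averaging over these maps gives
$$a_T=\int F_t\,d\mu_T,$$
with $F_t$ as in (4).

Let $\mathcal E$ be the event that $(\mathcal H,z)$ is admissible. By (2), $\mathbb P(\mathcal E^c)\le e^{-20\Lambda}$. On $\mathcal E^c$, the divergence defining $D(s)$ is at most $nL$.

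*Step 3: the Fourier levels.* For $1\le t\le|V_s|$, put
$$X_t=\Big(\frac p{1-p}\Big)^t\sum_{|T|=t}\mathbb E[\mathbf 1_{\mathcal E}a_T^2],$$
and put $X_t=0$ for larger $t$. For $t\le\Lambda$, Lemma 6 shows that on $\mathcal E$,
$$a_T^2\le2\gamma_t\,\mathrm{KL}(\mu_T\|\sigma^{\otimes t})+2\int(F_t'')^2\,d\mu_T.$$
The function $F_t''$ and the event $\mathcal E$ are determined by $(z,x_1,\dots,x_s)$. Given those variables, the average of $\mu_T$ is $\sigma^{\otimes t}$. So (7) gives
$$X_t\le\frac{(2k)^t}{t!}\Big(2t\gamma_tJ(s+t-1)+2(C\alpha)^{t/2}e^{-20\Lambda}\Big).$$

Now $k^2\alpha=\varepsilon^2\Lambda\le C$. We have $k\gamma_1\le C\varepsilon$, and $k^t\gamma_t\le C^t\varepsilon^2$ for $t\ge2$. With $J_*=\max_se^{-s}J(s)$, which is finite by (6), we obtain
$$X_t\le\frac{C^t}{t!}\Big(\varepsilon^{\min(t,2)}e^sJ_*+e^{-20\Lambda}\Big)\qquad(t\le\Lambda).\tag{9}$$

For the remaining levels, use Jensen's inequality and Lemma 5 with $q=2$. Since $\varepsilon\to0$,
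$$\sum_{\Lambda<t\le m}X_t\le\sum_{\Lambda<t\le m}\frac{(2k)^t}{t!}\Big(\frac{CtL^2}d\Big)^{t/2}\le\sum_{t>\Lambda}(C\varepsilon)^t\le e^{-20\Lambda}.\tag{10}$$

*Step 4: contraction.* Lemma 7 now gives
$$D(s)\le C\varepsilon e^sJ_*+e^{-10\Lambda}\qquad(s\le\Lambda).$$
By (6), $e^{-s}J(s)\le h+C\varepsilon J_*$ for $s\le\Lambda$. For $s>\Lambda$, the first bound in (6) gives $e^{-s}J(s)\le h$. Hence
$$J_*\le h+C\varepsilon J_*,$$
so $J_*\le2h$ for large $n$. Together with (1), this proves the first two claims.

If $s=0$, then $\mathcal H=\{0\}$ and $F_1=0$. Thus $X_1=0$. Now (9), (10) and Lemma 7 give $D(0)\le C\varepsilon^2h$. ∎

**Proof of Theorem 1.** The chain rule gives
$$\mathrm{KL}(P\|Q)=\sum_{v=2}^n\mathbb E\,\mathrm{KL}\big(\mathrm{Law}((A_{iv})_{i<v}\mid A[v-1])\,\big\|\,\mathrm{Bern}(p)^{\otimes(v-1)}\big).$$
By exchangeability we may replace $A_{iv}$ with $A_{in}$ in the $v$th term. Including more coordinates and conditioning on more variables can only increase that term. Hence each term is at most $D(0)$, and
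$$\mathrm{KL}(P\|Q)\le Cn\varepsilon^2h\le C(nh)^3/d.$$

The total variation bound is trivial if $d<(nh)^3$. Otherwise $d\ge(nh)^2(\log n)/C$, so the KL bound applies with a larger $K$. Pinsker's inequality finishes the proof. ∎

**Proof of Theorem 3.** Take $T=\{1,\dots,t-1,n\}$. Let $A'$ consist of the edge indicators not inside $T$. Given $x_T$, the graph $A[T]$ is independent of $A'$. Therefore
$$I(x_T;A\mid A[T])\le I(x_T;A')\le t\,I(z;x_1,\dots,x_{t-1},A'),$$
where the second step uses the chain rule and symmetry. Since $A'$ is determined by $(\mathcal G_{t-1},B^{(t-1)})$, the right side is at most $tD(t-1)$. Apply Proposition 8. ∎

## 5. One neighbourhood in the critical window

From now on we assume the hypotheses of Theorem 2. Sections 2–4 apply for some $K$, and
$$\varepsilon^2h\asymp1/n,\qquad\Lambda\asymp\log n.$$
We take $\mathcal H=\{0\}$, so $F_t=\int\prod_{i\le t}\kappa(z,x_i)\,\sigma(dz)$. Put
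$$w=\tau\sqrt d,\qquad b=\frac{\varphi(\Phi^{-1}(p))}p,\qquad\delta=\mathbb E[F_2\mid A_{12}=1],\qquad\vartheta=\delta\Big(\frac p{1-p}\Big)^{3/2}.$$

By (2) and (3), $0\le w\le\sqrt{2L}$ and $1-\Phi(w)\sim p$. The function $\varphi\circ\Phi^{-1}$ is concave and vanishes at $0$ and $1$, so $\varphi(w)\sim pb$. Gaussian tail estimates give $b^2\asymp L$, and $b^2\sim w^2\sim2L$ if $p\to0$.

**Lemma 9.** In both cases of Theorem 2,
$$\mathbb E\Big(\mathbb E[F_2\mid A]-\delta\,\frac{A_{12}-p}{1-p}\Big)^2\le C\varepsilon h\,\frac{L^2}d.$$
In case (a), $\delta\sim b^3/\sqrt d$, and hence $\vartheta^2\binom n3\to1/(6c)$.

*Proof.* Write $F_2=F(y)$, where $y=\langle x_1,x_2\rangle$. The projection of a uniform point onto a plane has uniform angle, and its length exceeds $u\in[0,1]$ with probability $(1-u^2)^{(d-2)/2}$. Computing the intersection of two caps in polar coordinates gives
$$p^2(1+F(y))=\frac1\pi\int_{(\arccos y)/2}^{\pi/2}\Big(1-\frac{\tau^2}{\cos^2\theta}\Big)_+^{(d-2)/2}d\theta.$$
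Put $y_0=10\sqrt{\Lambda/d}$. Uniformly for $|y|\le y_0$,
$$\frac{dF}{dy}=\frac{(1-2\tau^2/(1+y))^{(d-2)/2}}{2\pi p^2\sqrt{1-y^2}}=(1+o(1))\,b^2e^{w^2y}.\tag{11}$$

Let $\bar F(y)$ be $F$ evaluated at the point of $[-y_0,y_0]$ nearest to $y$. Since $w^2y_0\le C$, the function $\bar F$ is $CL$-Lipschitz. Since $|F|\le1/p$, (2) gives $\mathbb E(F-\bar F)^2\le e^{-40\Lambda}$.

Given either value of $A_{12}$, the density of $y$ is proportional to $(1-y^2)^{(d-3)/2}$ on an interval. Its negative logarithm has second derivative at least $d-3$. Under such a law, a centred $1$-Lipschitz function is subgaussian with variance proxy $1/(d-3)$, by the Bakry–Émery criterion and Herbst's argument [Le]. So (5) and Theorem 3 give
$$\mathbb E\big(\mathbb E[\bar F\mid A]-\mathbb E[\bar F\mid A_{12}]\big)^2\le\frac{CL^2}dI(x_1,x_2;A\mid A_{12})\le\frac{CL^2}d\,\varepsilon h.$$
Since $\mathbb EF=0$, we have $\mathbb E[F\mid A_{12}]=\delta(A_{12}-p)/(1-p)$. The first claim follows.

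In case (a), $w^2y_0\le20\varepsilon\sqrt\Lambda/k\to0$, so the derivative in (11) is $(1+o(1))b^2$. Let $y_+$ and $y_-$ have the laws of $y$ given $A_{12}=1$ and $A_{12}=0$. Since $y_+\ge y_-$,
$$\delta=(1-p)\,\mathbb E[F(y_+)-F(y_-)]=(1+o(1))\,b^2\,\mathbb Ey_++O(e^{-40\Lambda}).$$
Direct integration gives
$$p\,\mathbb Ey_+=\frac{\sqrt d\,(1-\tau^2)f_1(w)}{d-1}\sim\frac{pb}{\sqrt d}.$$
Thus $\delta\sim b^3/\sqrt d$. Finally, $n_*=nb^2p/(1-p)$. ∎

**Lemma 10.** In case (b), fix $t\ge2$. Conditionally on $A_{12}=1$,
$$F_t\to(e^\beta-1)\mathbf 1\{t=2\}\quad\text{in }L^2.$$
In particular, $\delta\to e^\beta-1$.

*Proof.* If $\xi$ has density $f_1$ conditioned on $\xi\ge w$, then $\xi/w\to1$ in probability, by (2) and $w^2\sim2L$. Thus, given $A_{12}=1$, we have $w^2\langle x_1,x_2\rangle\to\beta$ in probability. Every other inner product keeps its unconditional law, so $w^2\langle x_i,x_j\rangle\to0$ for the other pairs.

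Consider deterministic configurations with these limits, and let $U\subseteq\{1,\dots,t\}$. For $z\sim\sigma$, compare the joint density of $\xi_i=\sqrt d\langle z,x_i\rangle$, $i\in U$, with the product of its marginals. By (3), on the cube $[w,\sqrt{2(t+1)L}]^U$ their ratio is uniformly
$$\exp\Big(\sum_{i<j,\ i,j\in U}\langle x_i,x_j\rangle\xi_i\xi_j+o(1)\Big).$$
This ratio is bounded. By (2), both laws give mass $O(p^{t+1})$ to the rest of $[w,\infty)^U$. Integrating against the product law conditioned on $[w,\infty)^U$ gives
$$p^{-|U|}\,\sigma\{z:\langle z,x_i\rangle\ge\tau\text{ for all }i\in U\}\to\exp\big(\beta\,\mathbf 1\{1,2\in U\}\big).$$

Summing over $U$ with signs $(-1)^{t-|U|}$ proves convergence in probability. In Lemma 6, $F_t'$ is uniformly bounded, and $\mathbb E[(F_t'')^2\mid A_{12}=1]\le\|F_t''\|_2^2/p\to0$. So the convergence holds in $L^2$. ∎

Let $\ell_v$ be the conditional density under $P$ of the row $(A_{iv})_{i<v}$ given $A[v-1]$, with respect to independent $\mathrm{Bern}(p)$ entries. Set $\ell_v=1$ on histories of probability zero. Let $\mathbb E_v$ denote expectation when $A[v-1]$ has its law under $P$ and the row consists of fresh independent $\mathrm{Bern}(p)$ entries. Define
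$$Y_v=\vartheta\sum_{i<j<v}\chi_{ij}\chi_{iv}\chi_{jv}.$$

**Proposition 11.** Uniformly in $v\le n$, we can write $\ell_v=1+Y_v+R_v+R_v'$ with
$$\mathbb E_vR_v^2+\mathbb E_v|R_v'|=o(1/n).$$

*Proof.* Take $R_v=\ell_v^{\le m}-1-Y_v$ and $R_v'=\ell_v-\ell_v^{\le m}$. We have $\mathbb E_vY_v^2\le\vartheta^2n^2=O(1/n)$. By Lemma 7, it therefore suffices to bound $R_v$.

The expansion (8) holds for $\ell_v$ with $a_T=\mathbb E[F_t(x_T)\mid A[v-1]]$. Level one vanishes. By Lemma 9 and Jensen's inequality, level two of $R_v$ has expected squared norm at most $C\varepsilon^3h=o(1/n)$. The levels above $\Lambda$ are negligible, as in (10).

For $3\le t\le\Lambda$, level $t$ contributes at most $(2k)^t\mathcal V_t/t!$, where
$$\mathcal V_t=\mathbb E\big[\mathbb E[F_t\mid A]^2\big].$$
For $|T|=t$, the chain rule gives $I(x_T;A)\le tJ(t-1)\le2te^th$. Together with Lemma 6, this yields
$$\frac{(2k)^t}{t!}\mathcal V_t\le\frac{(C\varepsilon^2\Lambda)^{t/2}}{t!}\,\frac h\Lambda\le\frac{C^t}{t!}\,\frac{\sqrt{\varepsilon^2\Lambda}}n.\tag{12}$$
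In case (a), $\varepsilon^2\Lambda\asymp(\log n)/(kL)\to0$, which proves the claim.

In case (b), by (12) and dominated convergence, it suffices to show that $\mathcal V_t=o(p)$ for each fixed $t\ge3$. Let $T=\{1,\dots,t\}$, and let $\mathcal N$ be the event that $A[T]$ has no edges. By Lemma 10, the contribution of $\mathcal N^c$ is at most
$$t^2p\,\mathbb E[F_t^2\mid A_{12}=1]=o(p).$$
On $\mathcal N$, the posterior $\mu$ of $x_T$ given $A$ satisfies
$$\mathrm{KL}(\mu\|\sigma^{\otimes t})=\mathrm{KL}\big(\mu\,\|\,\sigma^{\otimes t}(\cdot\mid\mathcal N)\big)-\log\mathbb P(\mathcal N).$$
By Theorem 3, its expectation on $\mathcal N$ is $O(\varepsilon h+p)$. Since $\gamma_t=O(1/\Lambda)$ and $h=O(p\Lambda)$, Lemma 6 bounds the contribution of $\mathcal N$ by $O(\varepsilon p+p/\Lambda)=o(p)$. ∎

## 6. Proof of Theorem 2

### 6.1. Moments of $Y_v$

The estimates in this subsection hold uniformly in $v$, under both $\mathbb E_v$ and $\mathbb E_Q$. Under either law, the edges at any one vertex are independent $\mathrm{Bern}(p)$ variables.

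In case (a), put $U_j=\sum_{i<j}\chi_{ij}\chi_{iv}$. Its summands are independent and centred, with variance one and fourth moment at most $p^{-2}$. Hence $\mathbb EU_j^4\le3n^2+n/p^2$.

Given $A[v-1]$, the sum $Y_v=\vartheta\sum_{j<v}U_j\chi_{jv}$ is a sum of martingale differences. Rosenthal's martingale inequality [HH, Theorem 2.12] gives
$$\mathbb EY_v^4\le C\vartheta^4\Big(\mathbb E\big(\textstyle\sum_jU_j^2\big)^2+p^{-1}\sum_j\mathbb EU_j^4\Big)\le C\Big(\dfrac1{n^2}+\dfrac1{nk^2}\Big)=o(1/n).\tag{13}$$

In case (b), let $\Delta_v$ count the triangles with largest vertex $v$, and let $\deg_i$ denote degree in $A[v-1]$. Then $Y_v=\delta'(\Delta_v+Z_v)$, where $\delta'=\delta/(1-p)^3\to e^\beta-1>0$ and
$$Z_v=-p\sum_{i<v}A_{iv}\deg_i+\frac{p^2}2\sum_{i<v}\deg_i-p\sum_{i<j<v}(A_{iv}-p)(A_{jv}-p).$$
The row is independent of $A[v-1]$, and $\mathbb E\deg_i^2=O(1)$. Therefore
$$\mathbb EZ_v^2=O(n^{-2}).\tag{14}$$

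Put $N_v=(-\frac12-Y_v)_+$. In case (a), $N_v\le8Y_v^4$. In case (b), $N_v\le CZ_v^2$. Thus $\mathbb EN_v=o(1/n)$ in both cases.

### 6.2. An explicit approximation to $P$

Define
$$g_v=1+Y_v+N_v\ge\tfrac12,\qquad e_v=\mathbb E_Q[N_v\mid A[v-1]],\qquad\ell_v^*=\frac{g_v}{1+e_v}.$$
Each $\ell_v^*$ is a conditional probability density. So $dP^*/dQ=\prod_v\ell_v^*$ defines a probability measure. We show that $\mathrm{TV}(P,P^*)\to0$.

Since $g_v\ge1/2$,
$$(\sqrt{\ell_v}-\sqrt{g_v})^2\le\min\big(2(\ell_v-g_v)^2,\ |\ell_v-g_v|\big)\le8R_v^2+2|R_v'|+2N_v.$$
The conditional mean of $(\sqrt{g_v}-\sqrt{\ell_v^*})^2$ is $(\sqrt{1+e_v}-1)^2\le e_v$. Hence, by Proposition 11, the affinities
$$\rho_v=\mathbb E_Q\big[\sqrt{\ell_v\ell_v^*}\,\big|\,A[v-1]\big]$$
satisfy
$$\mathbb E_P\sum_v(1-\rho_v)\to0.\tag{15}$$

We now use a standard stopping argument for Hellinger processes; compare [JS]. Fix $\eta\in(0,1)$. Define $\tilde P$ by using $\tilde\ell_v=\ell_v^*$ when $\sum_{u\le v}(1-\rho_u)\le\eta$, and $\tilde\ell_v=\ell_v$ otherwise. This choice depends only on $A[v-1]$.

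The conditional affinities $\tilde\rho_v$ between $P$ and $\tilde P$ have product at least $1-\eta$ on every graph. Also, $\prod_v\big(\sqrt{\ell_v\tilde\ell_v}/\tilde\rho_v\big)$ is a probability density with respect to $Q$. So the affinity between $P$ and $\tilde P$ is at least $1-\eta$, and $\mathrm{TV}(P,\tilde P)\le\sqrt{2\eta}$.

The measures $\tilde P$ and $P^*$ agree on all graphs with $\sum_v(1-\rho_v)\le\eta$. Therefore
$$\mathrm{TV}(P,P^*)\le2\sqrt{2\eta}+P\Big(\sum_v(1-\rho_v)>\eta\Big).$$
Apply (15) and then let $\eta\to0$.

### 6.3. The limit under $Q$

By Section 6.1, under $Q$ we have $\sum_ve_v\to0$ in probability, and all $N_v$ vanish with probability tending to one. Thus
$$\log\frac{dP^*}{dQ}=\sum_v\log(1+Y_v)+o_Q(1).$$

*Case (a).* The $Y_v$ are martingale differences. The sum of their conditional variances is
$$\vartheta^2\sum_{i<j}(n-j)\chi_{ij}^2.$$
Its mean tends to $1/(6c)$, and its variance is $O(1/(n^2p))$. By (13), $\sum_v\mathbb EY_v^4\to0$. It follows that $\max_v|Y_v|\to0$ and $\sum_vY_v^2\to1/(6c)$ in probability.

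The martingale central limit theorem [HH, Corollary 3.1] gives
$$\sum_vY_v=\vartheta\binom n3^{1/2}S\ \Longrightarrow\ N\Big(0,\frac1{6c}\Big).$$
Taylor expansion now yields
$$\log\frac{dP^*}{dQ}=\frac S{\sqrt{6c}}-\frac1{12c}+o_Q(1).$$

*Case (b).* We use three classical facts about $G(n,p)$ with $np\to\lambda$ [JŁR]:

- $\Delta$ converges in law to $\mathrm{Poi}(\lambda^3/6)$.
- With probability tending to one, no two triangles share a vertex.
- The numbers $M_1$ of edges and $M_2$ of two-edge paths satisfy $M_1/n\to\lambda/2$ and $M_2/n\to\lambda^2/2$ in probability.

Expanding the signed triangle count gives, in probability,
$$\sum_vZ_v=-pM_2+p^2(n-2)M_1-p^3\binom n3\to-\frac{\lambda^3}6.$$
By (14), $\sum_vZ_v^2\to0$ in probability. With probability tending to one, every $\Delta_v$ is $0$ or $1$. Hence
$$\log\frac{dP^*}{dQ}=\Delta\log(1+\delta')+\delta'\sum_vZ_v+o_Q(1)=\beta\Delta-(e^\beta-1)\frac{\lambda^3}6+o_Q(1).$$

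*Conclusion.* In both cases $\log(dP^*/dQ)$ is tight, and $dP/dQ-dP^*/dQ\to0$ in $L^1(Q)$. So the same expansions hold for $\log(dP/dQ)$.

Finally, $\mathrm{TV}(P,Q)=\mathbb E_Q(1-dP/dQ)_+$. The integrand is a bounded continuous function of the likelihood ratio, so we may pass to the limit. In case (a), the limit is
$$2\Phi\Big(\frac1{2\sqrt{6c}}\Big)-1=\operatorname{Erf}\Big(\frac1{4\sqrt{3c}}\Big).$$
In case (b), the function $j\mapsto\exp(\beta j-(e^\beta-1)\lambda^3/6)$ is the likelihood ratio of $\mathrm{Poi}(e^\beta\lambda^3/6)$ to $\mathrm{Poi}(\lambda^3/6)$. The limit is therefore their total variation distance. ∎
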